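\documentclass[12pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\sing}{\mathrm{sing}}
\newcommand{\ddc}{\mathrm{dd^c}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\dc}{\mathrm{d^c}}
\newcommand{\Ric}{\mathrm{Ric}\,}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\tU}{\widetilde{U}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\hX}{\widehat{X}}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{theoalph}{Theorem}
\renewcommand{\thetheoalph}{\Alph{theoalph}}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}

\title[De Rham decomposition for singular varieties]{De Rham decomposition for singular K\"ahler varieties: holonomy, universal covers and structure}
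\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove de Rham's decomposition theorem for singular K\"ahler metrics, with no assumption on the curvature. Let $X$ be a compact normal K\"ahler space, endowed with a singular K\"ahler metric satisfying two mild growth conditions. We show that the universal cover of $X_\reg$ is the complement of an analytic subset of codimension at least two in the product prescribed by the holonomy. If $X$ is a klt variety and the potentials are bounded, then its universal quasi-\'etale cover is an isometric product of normal spaces. Both results come from a de Rham theorem for incomplete Riemannian manifolds whose boundary has codimension greater than two, a threshold which is sharp. As applications, we obtain the isometric decomposition of Campana, Demailly and Peternell for klt projective varieties with semipositive anticanonical bundle, and a version of Beauville's splitting conjecture for log canonical varieties with ample canonical bundle.
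\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A Riemannian manifold with reducible holonomy is locally a product. De Rham proved that completeness makes this decomposition global.

\begin{theo}\textup{\cite{dR52}}\label{classical}
The universal cover of a complete connected Riemannian manifold is isometric to a product $\R^k\times M_1\times\cdots\times M_r$, where each $M_i$ has irreducible holonomy.
\end{theo}

Combined with the existence of canonical metrics, this result yields the Beauville--Bogomolov decomposition \cite{Bea83}, its extension to semipositive anticanonical bundles \cite{CDP15}, and the splitting of the universal cover of a K\"ahler--Einstein manifold whose tangent bundle is a direct sum \cite{Bea00}.

On a singular variety $X$, canonical metrics still exist \cite{EGZ09,BG14}, and their holonomy still decomposes the tangent sheaf \cite{Gue16,GGK19}. But they live on $X_\reg$, where they are in general incomplete, and Theorem~\ref{classical} does not apply. To pass from the tangent sheaf to the variety, one has had to prove that the summands have algebraic leaves. This was done in \cite{Dru18,HP19} when $K_X\equiv0$, with the K\"ahler case reduced to the projective one in \cite{BGL22}, and in \cite{DGP24,Hor26} for Fano varieties. Dailly \cite{Dai26} has recently treated varieties with canonical singularities and semipositive anticanonical bundle, and he singles out the absence of a singular de Rham theorem as the main obstacle. These methods do not apply when the leaves are transcendental, as they are on an irreducible quotient of a polydisc. On the metric side, the flat factor of a singular Ricci-flat variety is split off in \cite{FGSW26} by means of synthetic Ricci bounds.\\

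In this article we prove the missing theorem. Its first form is purely Riemannian.

\begin{defi}\label{thin}
A connected Riemannian manifold $M$ has \emph{thin boundary} if there is a Lipschitz function $\rho:M\to(0,1]$ which tends to $0$ along every non-convergent Cauchy sequence, and such that for every bounded open subset $B\subset M$:
\begin{equation}\label{energy}
\liminf_{T\to\infty}\ \frac1T\int_{B\cap\{\rho>e^{-T}\}}|\nabla\log\rho|^2\,\dd\mathrm{vol}=0.
\end{equation}
\end{defi}

Complete manifolds have thin boundary. So does $M$ if, inside each bounded set, the volume is finite and the $t$-neighborhood of the Cauchy boundary has volume $o(t^2)$; see Remark~\ref{Minkowski}.

\begin{theoalph}\label{A}
Let $M$ be a Riemannian manifold of dimension at least $2$ with thin boundary. Then its universal cover $\tM$ is isometric to a dense open subset of a product
$$N=\R^k\times M_1\times\cdots\times M_r,$$
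where the $M_i$ are simply connected, with irreducible non-trivial holonomy. Parallel tensors and isometries of $\tM$ extend to $N$, the group $\pi_1(M)$ acts properly discontinuously on $N$, and $N\setminus\tM$ contains no submanifold of codimension $2$.
\end{theoalph}

The statement is false if $o(t^2)$ is replaced by $O(t^2)$, as the punctured flat torus shows. One cannot expect $\tM=N$ either: the regular locus of the Kummer surface $(\C^2/\Lambda)/\pm1$ is covered by $\C^2\setminus\frac12\Lambda$.\\

\noindent
\emph{Strategy of the proof}\\
Two vectors in distinct holonomy factors span a flat, totally geodesic surface. If this surface runs into the boundary, then $\log\rho$ has at least a logarithmic pole on it, and in dimension two such a pole costs a definite amount of energy. Averaging over the frame bundle, we deduce from \eqref{energy} that almost all of these surfaces are complete. The geodesic flows in distinct factors are then defined almost everywhere, and they commute. A formal computation with these flows compares the distance of $\tM$ with the distances measured along the factors, and this produces the manifolds $M_i$. The use of rectangles is classical in the complete case \cite{KN63,BH83}. Almost everywhere defined geodesic flows on singular spaces are studied in \cite{KLP21}, and our last step is in the spirit of Weil's regularization of birational actions \cite{Wei55}.\\

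Now let $(X,\theta)$ be a compact connected normal K\"ahler space. We fix a smooth function $\lambda\geq0$ on $X_\reg$ with logarithmic poles along $X_\sing$, as in Section~\ref{setup Kahler}.

\begin{defi}\label{tame}
A K\"ahler metric $\omega=\theta+\ddc\varphi$ on $X_\reg$ is \emph{tame} if:\\
$(a)$ $\omega\geq c\,e^{-a\lambda}\theta$ for some constants $a,c>0$,\\
$(b)$ for every $\varepsilon>0$, the function $\varphi+\varepsilon\lambda$ is bounded from below.
\end{defi}

Thus $\omega$ may degenerate polynomially along $X_\sing$, and its potential may be mildly unbounded. K\"ahler--Einstein metrics and shrinking K\"ahler--Ricci solitons on klt varieties are tame by \cite{CCH25}. So are the K\"ahler--Einstein metrics of log canonical varieties with ample canonical bundle.

We call an open subset of a normal space \emph{big} if its complement is analytic of codimension at least $2$.

\begin{theoalph}\label{B}
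Let $X$ be a compact normal K\"ahler space, and let $\omega$ be a tame K\"ahler metric. Then the universal cover of $(X_\reg,\omega)$ is holomorphically isometric to a big open subset of $\C^k\times M_1\times\cdots\times M_r$, where the $M_i$ are simply connected K\"ahler manifolds with irreducible holonomy.
\end{theoalph}

Nothing is assumed about the singularities beyond normality. Condition $(b)$ cannot be weakened to $\varphi=O(\lambda)$; see Remark~\ref{sharp}.\\

\noindent
\emph{Strategy of the proof}\\
We take for $\rho$ a power of $e^{-\lambda}$. By Stokes' formula, the limit in \eqref{energy} is proportional to the degree, with respect to $\theta$, of the exceptional divisor of a resolution. This degree vanishes because $X_\sing$ has codimension at least $2$. So Theorem~\ref{A} applies, and the missing set is then shown to be analytic by extending the graph of the covering map.\\

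If the local fundamental groups of $X_\reg$ are finite, the universal cover of $X_\reg$ extends to a normal space $\tX\to X$, the \emph{universal quasi-\'etale cover}. This is the case for klt varieties by \cite{Bra21}. We then get an exact analogue of Theorem~\ref{classical}.

\begin{theoalph}\label{C}
Let $X$ be a compact normal K\"ahler space with finite local fundamental groups, for instance a klt projective variety. Let $\omega$ be a tame K\"ahler metric with bounded potential. Then there is a holomorphic isometry
$$(\tX,\omega)\simeq(\C^k,\omega_{\mathrm{euc}})\times(X_1,\omega_1)\times\cdots\times(X_r,\omega_r).$$
Here $X_i$ is a normal complex space containing $M_i$ as a big open subset, and the K\"ahler metric $\omega_i$ of $M_i$ has locally bounded potentials on $X_i$.
\end{theoalph}

In particular, if $\pi_1(X_\reg)$ is finite, then a finite quasi-\'etale cover of $X$ is a product of compact irreducible pieces, and the leaves of the holonomy foliations have analytic closures of the same dimension. Algebraic integrability is thus a consequence of the decomposition.\\

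\noindent
\emph{Strategy of the proof}\\
A product structure is encoded by the map which takes $r+1$ points and keeps the $i$-th coordinate of the $i$-th point. This map decreases the metric. Since the potentials are bounded, it extends holomorphically across the singularities.\\

We give two applications. The first one is the singular form of the structure theorem of \cite{CDP15}. We write $\widetilde q(X)$ for the augmented irregularity. A variety is \emph{hereditarily rationally connected} if all its finite quasi-\'etale covers are rationally connected.

\begin{theoalph}\label{D}
Let $X$ be a klt projective variety, and let $\alpha\geq0$ be the curvature form of a smooth metric on $-K_X$. Let $\omega$ be the singular K\"ahler metric with $\Ric\omega=\alpha$ in a given ample class. Then there is a holomorphic isometry
$$\tX\simeq\C^{\widetilde q(X)}\times\prod_jY_j\times\prod_lS_l\times\prod_mZ_m,$$
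where the $Y_j$ are irreducible Calabi--Yau, the $S_l$ are irreducible holomorphic symplectic and the $Z_m$ are hereditarily rationally connected. All these factors are klt projective varieties with simply connected regular locus and irreducible holonomy.
\end{theoalph}

For canonical singularities, a holomorphic decomposition of this kind follows from \cite[Thm.~D and E]{Dai26}. For klt singularities, a coarser holomorphic decomposition with a single rationally connected factor is given in \cite{BF26}. We use the virtual abelianity of $\pi_1(X_\reg)$, proved in \cite{FGSW26,BF26}, to see that the factors are compact.

The second application concerns a case where the leaves need not be algebraic. Beauville's conjecture \cite{Bea00} predicts that a splitting of the tangent bundle into foliations comes from a splitting of the universal cover. A proof for compact K\"ahler manifolds and two summands is given in \cite{Ope26}; we do not use it.

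\begin{theoalph}\label{E}
Let $X$ be a log canonical projective variety with $K_X$ ample, and assume that $\mathcal T_X=\mathcal F_1\oplus\cdots\oplus\mathcal F_s$. Then the universal cover of $X_\reg$ is a big open subset of a product of K\"ahler--Einstein manifolds $N_1\times\cdots\times N_s$, in such a way that $\mathcal F_l$ lifts to the tangent bundle of $N_l$. If $X$ is klt, then this decomposition extends to a decomposition of $\tX$ as a product of normal spaces.
\end{theoalph}

Metrics with cone singularities along a divisor lie exactly at the threshold of Theorem~\ref{A}, and they are not treated here.

\section{Completeness of flat planes}

\subsection{Setup and notation}\label{setup}

Let $M$ be a Riemannian manifold of dimension $n\geq2$ with thin boundary. The holonomy of $\tM$ gives an orthogonal decomposition into parallel subbundles
$$T\tM=T_0\oplus T_1\oplus\cdots\oplus T_r.$$
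It acts trivially on $T_0$, while $T_1,\dots,T_r$ are irreducible, non-trivial and pairwise non-isomorphic. The decomposition is unique up to order. Every point is the center of a \emph{box}, that is, a neighborhood isometric to a product $W_0\times\cdots\times W_r$ of convex geodesic balls with $W_i$ tangent to $T_i$. These facts do not require completeness \cite[Ch.~IV, Thm.~5.4]{KN63}.

Let $\Gamma'\subset\pi_1(M)$ be the finite index subgroup preserving each $T_i$, and let $M':=\tM/\Gamma'$. The pull-back of $\rho$ shows that $M'$ has thin boundary. Indeed, in a Riemannian covering, a Cauchy sequence converges as soon as its image does.

Write $\R^n=V_0\oplus\cdots\oplus V_r$ with $\dim V_i=\mathrm{rk}\,T_i$. Let $b:P\to\tM$ be the bundle of linear isometries $e:\R^n\to T_x\tM$ sending each $V_i$ to $T_i$. It is a principal bundle under $\prod_i\mathrm O(V_i)$. We endow it with the measure $\nu$ given by the Riemannian volume and the Haar probability measure.

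For $\xi\in\R^n$, let $H_\xi$ be the horizontal vector field on $P$ which projects to $e(\xi)$ at $e$. We denote by $\phi_\xi$ its time-one flow, which is defined on an open subset of $P$. It transports $e$ along the geodesic with initial velocity $e(\xi)$. The bracket with $H_\xi$ exchanges standard horizontal fields and vertical fields. Hence $H_\xi$ is divergence-free and $\phi_\xi$ preserves $\nu$.

We say that $(\xi,\eta)\in V_i\times V_j$ is a \emph{flat pair} if $i\neq j$ or $i=j=0$. The curvature endomorphism of such a pair vanishes, so $[H_\xi,H_\eta]=0$.

\begin{rema}\label{Minkowski}
Let $\delta$ be the distance to the Cauchy boundary of a Riemannian manifold. Suppose that for each bounded open set $B$, the function $v(t):=\mathrm{vol}(B\cap\{\delta<t\})$ is finite and $v(t)=o(t^2)$. Then $\rho=\min(1,\delta)$ satisfies Definition~\ref{thin}, because the integral in \eqref{energy} is at most $v(1)+2\int_{e^{-T}}^1v(t)t^{-3}\dd t=o(T)$.
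\end{rema}

\subsection{Almost every flat plane is complete}

\begin{prop}\label{planes}
Let $\Pi\subset\R^n$ be a plane spanned by a flat pair. For almost every $e\in P$, the frame $\phi_v(e)$ is defined for all $v\in\Pi$, and $\phi_u\phi_v(e)=\phi_{u+v}(e)$ for all $u,v\in\Pi$.
\end{prop}

\begin{proof}
Trajectories lift to coverings, so we may work on the bundle $P/\Gamma'$ over $M'$. Let $R(e)\in(0,\infty]$ be the radius of the largest open disc $D_e\subset\Pi$ centered at $0$ on which $v\mapsto\phi_v(e)$ is defined. The function $R$ is lower semicontinuous.

The fields $H_u$, $u\in\Pi$, commute. So for $v\in D_e$ we have $\phi_{v+u}(e)=\phi_u\phi_v(e)$ when $u$ is small, and the derivative of $v\mapsto\phi_v(e)$ in the direction $u$ is $H_u$. When $R(e)=\infty$, this gives the stated identity for all $u,v$. In general, it shows that
$$\sigma_e:D_e\to M',\qquad\sigma_e(v):=b(\phi_v(e)),$$
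is an isometric immersion. We have to prove that $R=\infty$ almost everywhere.

Set $f_T:=\min(-\log\rho,T)$, and let
$$\ell_T(x):=\limsup_{y\to x}\frac{|f_T(y)-f_T(x)|}{d(x,y)}.$$
This Borel function bounds the derivative of $f_T$ along unit speed curves. It is almost everywhere equal to $|\nabla\log\rho|$ on $\{\rho>e^{-T}\}$, and to $0$ elsewhere.\\

\noindent
\textbf{Step 1 : Energy of an incomplete disc}\\
Assume that $R=R(e)$ is finite. Then there is $q\in\Pi$ with $|q|=R$ such that $\phi_q(e)$ is not defined. The geodesic $t\mapsto\sigma_e(tq)$ has no limit in $M'$ as $t\to1$, since otherwise the trajectory of $e$ would stay in a compact set and would extend. Hence $\rho$ tends to $0$ along it. If $C$ is the Lipschitz constant of $\rho$, then $\rho\circ\sigma_e$ is $C$-Lipschitz on the convex set $D_e$, and therefore
$$\rho(\sigma_e(v))\leq C|v-q|\qquad\text{for all }v\in D_e.$$

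The disc $D_e$ contains the sector of points $q+su$, where $0<s\leq R$ and $u$ is a unit vector making an angle at most $\pi/4$ with $-q$. On the arc $s=R$, the function $-\log\rho\circ\sigma_e$ is bounded by some constant $A$. On the arc $s=s_T:=e^{-T}/C$, we have $f_T\circ\sigma_e=T$. For large $T$, the Cauchy--Schwarz inequality along each ray gives
\begin{equation}\label{length area}
(T-A)^2\leq\log(R/s_T)\int_{s_T}^R\ell_T\bigl(\sigma_e(q+su)\bigr)^2\,s\,\dd s.
\end{equation}
Since $\log(R/s_T)=T+O(1)$, integrating in $u$ yields
\begin{equation}\label{lower}
\liminf_{T\to\infty}\frac1T\int_{D_e}\ell_T(\sigma_e(v))^2\,\dd v\geq\frac\pi2.
\end{equation}

\noindent
\textbf{Step 2 : Averaging over the frames}\\
Fix $L>0$ and a bounded open set $B\subset M'$. Let $B_L$ be the $L$-neighborhood of $B$, and let $Z$ be the set of frames over $B$ with $R(e)\leq L$. For a fixed $v$, the map $\phi_v$ sends $\{e\in Z:R(e)>|v|\}$ injectively into $b^{-1}(B_L)$, and it preserves $\nu$. By Fubini's theorem,
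$$\int_Z\left(\frac1T\int_{D_e}\ell_T(\sigma_e(v))^2\,\dd v\right)\dd\nu(e)\leq\frac{\pi L^2}{T}\int_{B_L}\ell_T^2\,\dd\mathrm{vol}.$$
By \eqref{energy}, the right-hand side tends to $0$ along a sequence $T\to\infty$. Fatou's lemma and \eqref{lower} give $\nu(Z)=0$. As $B$ and $L$ are arbitrary, the proposition follows.
\end{proof}

\section{The Riemannian decomposition}

The goal of this section is to prove Theorem~\ref{A}. If $T\tM=T_1$ there is nothing to do, so we exclude this case. Every vector of every $V_i$ then lies in a plane spanned by a flat pair.

\subsection{Words}

A \emph{letter of type $i$} is either a flow $\phi_\xi$ with $\xi\in V_i$, or a rotation $\tau_h:e\mapsto e\circ h$ with $h\in\mathrm O(V_i)$. A \emph{word} is a finite sequence of letters. We also view it as a partially defined self-map of $P$, by composition.

By Proposition~\ref{planes}, a word is a measure preserving diffeomorphism between two open subsets of full measure. We write $w\sim w'$ if two words agree almost everywhere. This relation is compatible with composition and inversion. Letters of distinct types commute up to $\sim$: for two flows this is Proposition~\ref{planes}, and for the remaining cases we use $\tau_h\phi_\xi=\phi_{h^{-1}\xi}\tau_h$. Let $w_i$ be the word obtained from $w$ by keeping only the letters of type $i$. Then
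$$w\sim w_0w_1\cdots w_r,$$
and the factors may be taken in any order.

For a piecewise smooth path $c$ in $\tM$, let $L_i(c)$ be the integral of the norm of the $T_i$-component of its velocity. A word $w$ defined at $e$ describes a broken geodesic from $b(e)$ to $b(we)$, which we call its \emph{track}. The value of $L_i$ on the track is the sum $L_i(w)$ of the norms $|\xi|$ over the flows of type $i$ in $w$. It does not depend on $e$.

Conversely, let $c$ be a path, and let $e$ be a frame over its origin. Cut $c$ into pieces contained in small boxes, and replace each piece by successive geodesic segments in the factors. We obtain a word $w$ without rotations, defined at $e$, with $L_i(w)\leq L_i(c)$ for all $i$. Its track has the same ends as $c$ and lies in any prescribed neighborhood of $c$. By appending rotations, we may also prescribe the final frame.

The simple connectedness of $\tM$ enters through the next lemma.

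\begin{lemm}\label{loops}
Let $w$ be a word defined at $e$, with $we=e$. Then for each $i$, there is a word $t$ defined at $e$ such that $te=e$ and $t\sim w_i$.
\end{lemm}

\begin{proof}
Call a word which is defined at $e$ and fixes $e$ a \emph{loop at $e$}. Call it \emph{good} if it satisfies the conclusion. We make four observations.
\begin{itemize}
\item Products and inverses of good loops at $e$ are good.
\item Goodness is not affected by cancelling a letter against its inverse, or by subdividing $\phi_\xi$ into $\phi_{(1-s)\xi}\phi_{s\xi}$ with $0\leq s\leq1$.
\item A loop $u$ whose track lies in a box is good. Indeed, over the box, $P$ is the product of the frame bundles of the $W_i$, and letters of type $i$ act on the $i$-th factor only. So $u_i$ is itself a loop at the same frame.
\item If $c$ is a word defined at $e$ and $u$ is a good loop at $ce$, then $c^{-1}uc$ is a good loop at $e$. Indeed, let $t\sim u_i$ be a loop at $ce$. As $c_j$ commutes with $u_i$ and $c_i$ for $j\neq i$, we have
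$$(c^{-1}uc)_i=c_i^{-1}u_ic_i\sim c^{-1}u_ic\sim c^{-1}tc,$$
and the last word is a loop at $e$.
\end{itemize}

The track of $w$ bounds a continuous disc in $\tM$. Triangulate the disc so finely that each triangle $\Delta$ is mapped into a box $W_\Delta$. After subdividing letters, we may attach a frame to each boundary vertex and a word to each boundary edge, in such a way that $w$ is the product of these words. Choose a frame over each interior vertex. For an interior edge shared by $\Delta$ and $\Delta'$, choose a word joining the frames at its ends, with track in $W_\Delta\cap W_{\Delta'}$.

The boundary of each triangle is now a loop with track in a box, so it is good. Up to cancellations, $w$ is a product of conjugates of these loops by edge paths. Hence $w$ is good.
\end{proof}

\subsection{Distances along the factors}

Let $d$ be the Riemannian distance of $\tM$. Define $d_i(x,x')$ as the infimum of $L_i(c)$ over the paths $c$ from $x$ to $x'$. This is a pseudo-distance with $d_i\leq d$, so it is continuous. As explained above, it can be computed with words.

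\begin{prop}\label{distance}
We have $d\leq d_0+\cdots+d_r$.
\end{prop}

\begin{proof}
Let $e,e'$ be frames over $x,x'$. Let $w,w^0,\dots,w^r$ be any words sending $e$ to $e'$. Lemma~\ref{loops}, applied to $w^{-1}w^i$, gives a word $t^i$ fixing $e$ with $t^i\sim w_i^{-1}w^i_i$. Set $z:=w^0_0w^1_1\cdots w^r_r$. Since distinct types commute,
$$z\sim w\,(w_0^{-1}w^0_0)\cdots(w_r^{-1}w^r_r)\sim w\,t^0\cdots t^r.$$
The last word is defined and continuous at $e$, with value $e'$. So there are frames $e_m\to e$ at which $z$ is defined and such that $ze_m\to e'$. The tracks of $z$ have length $\sum_iL_i(w^i)$, hence $d(x,x')\leq\sum_iL_i(w^i)$. We conclude by taking the infimum over each $w^i$ separately.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
For $0\leq i\leq r$, let $(M_i,d_i)$ be the metric space obtained from $\tM$ by identifying points at $d_i$-distance zero. Let $p_i:\tM\to M_i$ be the projection. Below, $e_m\to e$ always denotes a sequence of frames at which the finitely many relations $\sim$ under consideration are equalities.\\

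\noindent
\textbf{Step 1 : The spaces $M_i$ are Riemannian manifolds}\\
Take a box centered at $x$. Identify $W_i$ with the slice through $x$, and let $B_i\subset W_i$ be the ball of small radius $\varepsilon$ around $x$. On $B_i$ we have $d_j=0$ for $j\neq i$, so $d_i=d$ by Proposition~\ref{distance}. For small $\varepsilon$, this is the Riemannian distance of $W_i$. Hence $p_i$ maps $B_i$ isometrically into the ball of radius $\varepsilon$ around $p_i(x)$.

This map is onto. Indeed, let $d_i(x,x')<\varepsilon$. Choose a frame $e$ over $x$ and a word $w$ with $b(we)=x'$ and $L_i(w)<\varepsilon$. Then $w_i$ is defined at $e$, and its track ends at a point $x''\in B_i$. The frame $we_m$ is obtained from $w_ie_m$ by letters of types other than $i$, so $d_i(b(w_ie_m),b(we_m))=0$. In the limit, $d_i(x'',x')=0$.

So $M_i$ is locally isometric to Riemannian manifolds, and the transition maps are smooth by the Myers--Steenrod theorem. Near $x$, the map $p_i$ is the projection of the box to $W_i$. Consequently $p:=(p_0,\dots,p_r):\tM\to\prod_iM_i$ is a local isometry. It is injective by Proposition~\ref{distance}.\\

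\noindent
\textbf{Step 2 : The image is dense}\\
Let $x_0,\dots,x_r\in\tM$. Fix a frame $e$ and words $w^i$ with $b(w^ie)=x_i$, and set $z:=w^0_0\cdots w^r_r$. Both $ze_m$ and $w^ie_m$ are obtained from $w^i_ie_m$ by letters of types other than $i$. Thus $p_i(b(ze_m))=p_i(b(w^ie_m))$, which tends to $p_i(x_i)$ for every $i$.\\

\noindent
\textbf{Step 3 : The flat factor}\\
Let $k:=\mathrm{rk}\,T_0$. Integrating an orthonormal basis of parallel $1$-forms gives a map $D:\tM\to\R^k$ with $|D(x)-D(x')|\leq d_0(x,x')$. Conversely, let $e$ be a frame over $x$, and let $w$ be a word without rotations such that $b(we)=x'$. Let $\xi$ be the sum of the vectors occurring in $w_0$. Then $|\xi|=|D(x)-D(x')|$, and $w\sim\phi_\xi w_1\cdots w_r$ by Proposition~\ref{planes}. Evaluating at $e_m$ and passing to the limit gives $d_0(x,x')\leq|\xi|$.

So $D$ identifies $(M_0,d_0)$ with an open subset of $\R^k$. This subset is dense, because each $\phi_\xi$ is defined almost everywhere. We may thus regard $\tM$ as a dense open subset of $N:=\R^k\times M_1\times\cdots\times M_r$. Since $d_i$ is at most the Riemannian distance of the $i$-th factor, Proposition~\ref{distance} gives
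\begin{equation}\label{bilip}
d_N\leq d\leq\sqrt{r+1}\;d_N\qquad\text{on }\tM.
\end{equation}

\noindent
\textbf{Step 4 : Conclusion}\\
By density and \eqref{bilip}, every loop of $N$ is homotopic to a loop of $\tM$. So the $M_i$ are simply connected. The holonomy of $M_i$ contains that of $T_i$, hence it is irreducible and non-trivial for $i\geq1$.

Let $s$ be a parallel tensor on $\tM$. By \eqref{bilip}, two nearby points $y,y'\in\tM$ are joined inside $\tM$ by a path of length $O(d_N(y,y'))$. Locally uniformly on $N$, parallel transport along this path differs by $O(d_N(y,y')^2)$ from parallel transport along the geodesic of $N$. Hence $s$ extends continuously to $N$, and the extension is parallel.

An isometry of $\tM$ permutes the $T_i$, hence the $d_i$, so it extends to $N$. Suppose that $\pi_1(M)$ does not act properly discontinuously on $N$. The isometry group of $N$ acts properly \cite[Ch.~I, \S4]{KN63}, so a sequence of distinct deck transformations $\gamma_m$ converges to an isometry $\gamma$. Choose $x\in\tM\cap\gamma^{-1}(\tM)$. Then $\gamma_mx$ converges in $\tM$, which is absurd.

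Finally, let $S:=N\setminus\tM$. By \eqref{bilip}, a sequence of $\tM$ tending to a point of $S$ is a non-convergent Cauchy sequence, and so is its image in $M$. Therefore:
\begin{equation}\label{rho on S}
\text{the lift of $\rho$, extended by $0$ on $S$, is Lipschitz on $N$.}
\end{equation}
Suppose that $S$ contains a submanifold of codimension $2$. Take a small relatively compact tube around it, with normal polar coordinates. An open set of normal rays ends in a compact subset of $\tM$, and \eqref{length area} applies to these rays. So the energy of $\min(-\log\rho,T)$ on the tube is at least $cT$ for large $T$, with $c>0$. But the trace of the tube on $\tM$ maps with bounded multiplicity to a bounded subset of $M$. This contradicts \eqref{energy}.
\end{proof}

\section{Tame K\"ahler metrics}

\subsection{Setup and notation}\label{setup Kahler}

Let $(X,\theta)$ be a compact connected normal K\"ahler space of dimension $n$, and let $U:=X_\reg$. Cover $X$ by finitely many open sets on which the ideal of $X_\sing$ has generators $f_{j,1},f_{j,2},\dots$. Choose subordinate smooth cut-off functions $\chi_j$ without common zero, and set
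$$e^{-\lambda}:=\sum_j\chi_j^2\sum_l|f_{j,l}|^2,$$
normalized so that $\lambda\geq0$. Then $\lambda$ is an exhaustion function of $U$, and $\ddc\lambda\leq C_0\theta$ for some $C_0>0$ by the gluing computation of \cite[Lemma~3.5]{Dem92}. Other choices change $\lambda$ by a bounded function.

Let $\mu:\hX\to X$ be a log resolution of the ideal of $X_\sing$ which is an isomorphism over $U$, and let $\kappa$ be a K\"ahler form on $\hX$. The ideal becomes $\mathcal O(-E)$ for an exceptional divisor $E$, and $e^{-\lambda}=|s_E|^2$ for a smooth metric on $\mathcal O(E)$. Hence $\ddc\lambda$ is the restriction to $U$ of a smooth form $\Theta\in c_1(E)$.

Let $\omega=\theta+\ddc\varphi$ be tame. As $X$ is normal, $\varphi$ extends to a $\theta$-psh function on $X$. In particular, it is bounded from above.

\subsection{Tame metrics have thin boundary}

\begin{prop}\label{flux}
The measure $(\omega+\kappa)^n$ has finite mass on $U$, and
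\begin{equation}\label{zero flux}
\int_{\{\lambda<T\}}\dd\lambda\wedge\dc\lambda\wedge\omega^{n-1}=o(T).
\end{equation}
Consequently, $(U,\omega)$ has thin boundary.
\end{prop}

\begin{proof}
We use the monotonicity theorem \cite[Thm.~1.16]{BEGZ10}. For closed positive $(1,1)$-currents on $\hX$ in fixed classes, with potentials locally bounded on $U$, it states that the mass of their product on $U$ can only decrease when the potentials become more singular. Comparing $\varphi$ with $0$ gives the first assertion.

For small $\varepsilon$, the function $-\varepsilon\lambda$ is $\theta$-psh, and $\theta-\varepsilon\ddc\lambda\geq(1-C_0\varepsilon)\theta$. By $(b)$, it is more singular than $\varphi$. So for every K\"ahler form $\beta$ on $\hX$:
$$(1-C_0\varepsilon)^{n-1}\int_U\beta\wedge\theta^{n-1}\leq\int_U\beta\wedge\omega^{n-1}\leq\int_U\beta\wedge\theta^{n-1}.$$
Letting $\varepsilon\to0$, we get equality on the right. Now $\Theta$ is a difference of K\"ahler forms and $\dim\mu(E)\leq n-2$, hence
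$$\int_U\Theta\wedge\omega^{n-1}=\int_E\mu^*\theta^{n-1}=0.$$
The function $(T-\lambda)_+$ is Lipschitz with compact support in $U$. By Stokes' formula,
$$\frac1T\int_{\{\lambda<T\}}\dd\lambda\wedge\dc\lambda\wedge\omega^{n-1}=\int_U\Bigl(1-\frac\lambda T\Bigr)_+\Theta\wedge\omega^{n-1}.$$
This tends to $0$ by dominated convergence, which proves \eqref{zero flux}.

Set $\rho:=e^{-(1+a/2)\lambda}$. The function $e^{-\lambda}$ is smooth on $X$, so $|\dd\rho|_\theta=O(e^{-a\lambda/2})$. By $(a)$, $|\dd\rho|_\omega$ is bounded, and $\rho$ is Lipschitz. The sets $\{\rho\geq\varepsilon\}$ are compact, so $\rho$ tends to $0$ along non-convergent Cauchy sequences. Finally, \eqref{energy} follows from \eqref{zero flux}.
\end{proof}

\subsection{Analyticity of the missing set}

\begin{proof}[Proof of Theorem~\ref{B}]
Let $\Phi:\tU\to U$ be the universal cover. By Proposition~\ref{flux} and Theorem~\ref{A}, we can write $\tU=N\setminus S$. The complex structure is parallel, so it preserves each $T_i$ and extends to $N$. Thus $N=\C^k\times M_1\times\cdots\times M_r$ is a product of K\"ahler manifolds, where $k$ now denotes the complex dimension of the flat factor. It remains to prove that $S$ is analytic, since Theorem~\ref{A} then excludes components of complex codimension one.

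Let $B\Subset N$ be a coordinate ball, and let $\psi$ be a bounded smooth potential of the K\"ahler form of $N$ on $B$. On $B\setminus S$, we have
\begin{equation}\label{potential}
\ddc(\psi-\varphi\circ\Phi)=\Phi^*\theta.
\end{equation}
So $v:=\psi-(\varphi+\lambda/C_0)\circ\Phi$ is psh on $B\setminus S$. By \eqref{rho on S}, $\lambda\circ\Phi$ tends to $+\infty$ along $S$, and then $v$ tends to $-\infty$ by $(b)$. Hence $v$ extends to a psh function on $B$, and the closed set $S\cap B=\{v=-\infty\}$ is complete pluripolar.

Let $G\subset(B\setminus S)\times\hX$ be the graph of $\Phi$. By proper discontinuity, the fibers of $\Phi$ in $B$ have at most $m$ points for some $m$. So the volume of $G$ is at most $m\int_U(\omega+\kappa)^n$, which is finite. By the Skoda--El Mir theorem, the trivial extension of the current $[G]$ to $B\times\hX$ is closed \cite[Ch.~III, \S2]{Dem12}. Its Lelong numbers are at least $1$ on $\overline G$ and vanish elsewhere. So $\overline G$ is analytic by Siu's theorem \cite[Ch.~III, \S8]{Dem12}.

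Since $\lambda\circ\Phi\to+\infty$ along $S$, the set $S\cap B$ is the image of $\overline G\cap(B\times E)$ under the proper projection to $B$. It is analytic by Remmert's theorem.
\end{proof}

\begin{rema}\label{sharp}
Let $C$ be a curve of genus at least $2$. The Stein factorization $\mu:C\times C\to X$ of the difference map to the Jacobian contracts exactly the diagonal $\Delta$, and $K_{C\times C}+2\Delta$ is numerically the pull-back of an ample class. The product of the K\"ahler--Einstein metrics is therefore of the form $\theta+\ddc\varphi$ on $X_\reg$, with $\varphi=2\log|s_\Delta|^2+O(1)$. It satisfies $(a)$, and $\varphi=O(\lambda)$ near the singular point.

However, Theorem~\ref{B} fails for this metric. Otherwise the natural map from $\tU$ to the bidisc would extend to $M_1\times M_2$, as a product of two surjective maps to the disc. The preimage of the diagonal would be a non-empty hypersurface disjoint from $\tU$.
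\end{rema}

\section{Extension across the singular locus}

We say that $X$ has \emph{finite local fundamental groups} if each point has a connected neighborhood $O$ such that $\pi_1(O_\reg)$ is finite. We assume this from now on in this section. By the Grauert--Remmert theorem, $\tU$ is a big open subset of a normal space $\tX$, and $\Phi$ extends to a map $\tX\to X$ which is a disjoint union of finite covers over each such $O$. We still write $\theta$ and $\varphi$ for their pull-backs to $\tX$.

\begin{lemm}\label{extension}
Let $V$ be a normal complex space, $Z\subset V$ a nowhere dense analytic subset, and $f:V\setminus Z\to\tX$ a holomorphic map. Assume that each point of $V$ has a neighborhood $V'$ such that $V'\setminus Z$ carries a bounded psh function $u$ with $\ddc u\geq f^*\theta$. Then $f$ extends holomorphically to $V$.
\end{lemm}

\begin{proof}
The statement is local, so we assume that $V=V'$. We first extend $\Phi\circ f$. On a resolution of $V$, the function $u$ extends to a bounded psh function. By the Chern--Levine--Nirenberg inequalities, the graph of $\Phi\circ f$ has finite volume over compact subsets. As $X$ is compact, Bishop's theorem \cite{Bis64} shows that $\Phi\circ f$ is meromorphic.

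Choose a proper modification $W\to V$, with $W$ smooth, on which $\Phi\circ f$ becomes a holomorphic map $g:W\to X$. Then $u$ extends to a bounded psh function on $W$, and $u-\vartheta\circ g$ is psh for every local potential $\vartheta$ of $\theta$. A fiber $F$ of $W\to V$ is compact and connected, so $u$ is constant on $F$. Thus $-\vartheta\circ g$ is psh along $F$. Since $\vartheta$ is strictly psh, $g$ is constant on $F$. By normality, $g$ descends to a holomorphic map $V\to X$.

Shrink $V$ so that it is connected and mapped into one of the sets $O$. Then $V\setminus Z$ is connected, so $f$ takes its values in a single finite cover of $O$. Hence $f$ is locally bounded, and it extends by Riemann's theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
We write $N=M_0\times\cdots\times M_r$, where now $M_0:=\C^k$. The projections are denoted by $p_i$.\\

\noindent
\textbf{Step 1 : Extension of the product law}\\
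Since $\varphi$ is bounded, \eqref{potential} and Lemma~\ref{extension} show that the inclusion $\tU\to\tX$ extends to a holomorphic map $j:N\to\tX$. Define
$$m:\tU^{r+1}\to\tX,\qquad m(x_0,\dots,x_r):=j\bigl(p_0(x_0),\dots,p_r(x_r)\bigr).$$
Outside the analytic set where $(p_0(x_0),\dots,p_r(x_r))\in S$, we have $m^*\omega\leq\sum_i\mathrm{pr}_i^*\omega$. Let $\psi_0,\dots,\psi_r$ be bounded local potentials of $\omega$ on $\tX$. Then the bounded function
$$u:=\sum_i\psi_i\circ\mathrm{pr}_i-\varphi\circ m$$
satisfies $\ddc u\geq m^*\theta$ outside this analytic set, and it extends across it with the same inequality. By Lemma~\ref{extension}, $m$ extends to a holomorphic map $m:\tX^{r+1}\to\tX$.

For $x\in\tX$ and $\mathbf x^i=(x^i_0,\dots,x^i_r)\in\tX^{r+1}$, we have
\begin{equation}\label{band}
m(x,\dots,x)=x,\qquad m\bigl(m(\mathbf x^0),\dots,m(\mathbf x^r)\bigr)=m(x^0_0,\dots,x^r_r).
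\end{equation}
Indeed, these identities are clear on dense open subsets.\\

\noindent
\textbf{Step 2 : The factors}\\
Fix $o\in\tU$, and let $\sigma_i(x):=m(o,\dots,x,\dots,o)$, with $x$ in position $i$. By \eqref{band},
$$\sigma_i\bigl(m(x_0,\dots,x_r)\bigr)=\sigma_i(x_i),\qquad m\bigl(\sigma_0(x),\dots,\sigma_r(x)\bigr)=x.$$
In particular, $\sigma_i$ is a retraction onto its fixed locus $X_i$, which is a closed analytic subset of $\tX$. Moreover, $\sigma:=(\sigma_0,\dots,\sigma_r):\tX\to\prod_iX_i$ is an isomorphism with inverse $m$. As $\tX$ is normal, so are the $X_i$.\\

\noindent
\textbf{Step 3 : The metrics}\\
Let $j_i:M_i\to X_i$ be the restriction of $j$ to the $i$-th slice through $o$. On $\tU$ we have $\sigma_i=j_i\circ p_i$, so $\sigma\circ j=j_0\times\cdots\times j_r$. By normality, $p_0:\tU\to\C^k$ extends to $\tX$, and its restriction to $X_0$ is inverse to $j_0$. So $X_0\simeq\C^k$.

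Let $i\geq1$. Then $p_i(\tU)=M_i$ by construction, and $j$ is the identity on the dense open set $\tU$. Hence $j_i$ is a local isomorphism, and it is injective. A point $y\in X_i$ lies outside its image if and only if $\sigma_i^{-1}(y)\subset\tX\setminus\tU$. Such points form an analytic subset of codimension at least $2$. So $M_i$ is a big open subset of $X_i$.

By Theorem~\ref{B}, we have $\omega=\sum_i\sigma_i^*\omega_i$ on $\tU$. Bounded local potentials of $\omega_i$ are obtained by restricting those of $\omega$ to $X_i$. The equality then holds on $\tX$ in the sense of currents, since neither side charges proper analytic subsets.
\end{proof}

\section{Nonnegative Ricci curvature}

The estimate \eqref{zero flux} also gives a short proof of the form of Bochner's principle that we need. Related statements are proved by approximation in \cite{Gue16,GGK19,Dai26}.

\begin{lemm}\label{Bochner}
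Let $\omega$ be tame, and let $\mathcal E$ be a hermitian holomorphic vector bundle on $U$ with seminegative mean curvature. Then any holomorphic section $s$ of $\mathcal E$ with $|s|\leq Ce^{C\lambda}$ for some $C>0$ is parallel.
\end{lemm}

\begin{proof}
Set $v:=\log(1+|s|^2)$. Bochner's formula gives $\Delta v\geq|\nabla s|^2/(1+|s|^2)^2$. Let $\chi\geq0$ be a smooth function equal to $1$ on $(-\infty,1/2]$ and to $0$ on $[1,\infty)$. Then
$$\int_U\chi\Bigl(\frac\lambda T\Bigr)\ddc v\wedge\omega^{n-1}=\int_Uv\left(\frac{\chi''(\lambda/T)}{T^2}\,\dd\lambda\wedge\dc\lambda+\frac{\chi'(\lambda/T)}T\,\Theta\right)\wedge\omega^{n-1}.$$
The integrand on the right is supported in $\{T/2\leq\lambda\leq T\}$, where $v=O(T)$. By Proposition~\ref{flux}, both terms tend to $0$ as $T\to\infty$. Hence $\nabla s=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{D}]
By \cite{EGZ09}, the metric $\omega$ is smooth on $X_\reg$, with bounded potential. Its volume form is an adapted measure, so its density is in $L^p$ for some $p>1$ and has integrable logarithm. Since $\Ric\omega\geq0$, we have $\omega\geq c\,\theta$ by \cite[Thm.~1.2]{CCH25}. Thus $\omega$ is tame, and Theorem~\ref{C} gives $\tX\simeq\C^k\times\prod_iX_i$.\\

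\noindent
\textbf{Step 1 : Compactness of the factors}\\
By \cite[Thm.~4]{BF26}, the group $\pi_1(X_\reg)$ is virtually abelian, because $X$ is klt and projective and $-K_X$ is nef. Passing to a finite quasi-\'etale cover changes neither $(\tX,\omega)$ nor $\widetilde q(X)$, and it preserves our assumptions \cite[\S3.1]{Dai26}. So we may assume that $\pi_1(X_\reg)$ is free abelian.

The local fundamental groups then have trivial image. Hence $\tX\to X$ is \'etale, and $\pi_1(X_\reg)\simeq\pi_1(X)$. Since $X$ has rational singularities, the Albanese morphism $X\to A$ induces an isomorphism $\pi_1(X)\simeq\pi_1(A)\simeq\Z^{2q}$. The same holds on every further finite quasi-\'etale cover, so $q=\widetilde q(X)$. Moreover $\tX=X\times_A\C^q$, so the lifted map $\tX\to\C^q$ is proper.

By Lemma~\ref{Bochner}, applied to $\Omega^1_U$, the $1$-forms coming from $A$ are parallel. Therefore $\tX\to\C^q$ is the projection to $\C^k$ followed by a surjective affine map. Properness forces $k=q$ and the compactness of the $X_i$.\\

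\noindent
\textbf{Step 2 : Identification of the factors}\\
Each $X_i$ is finite over its image in $X$, hence projective. It is klt because the product is klt, and its regular locus is simply connected because $M_i$ is. Restricting the Monge--Amp\`ere equation to $X_i$, we see that $\omega_i$ is the singular K\"ahler metric with Ricci form $\alpha_i:=\alpha_{|X_i}$ in the restricted ample class. Its holonomy is connected and irreducible.

If $\alpha_i=0$, then a parallel volume form trivializes $K_{X_i}$, so $X_i$ has canonical singularities. By the Berger--Simons theorem, the holonomy is special unitary or symplectic. Accordingly, $X_i$ is irreducible Calabi--Yau or irreducible holomorphic symplectic \cite[Prop.~12.10]{GGK19}.

If $\alpha_i\neq0$, then either the holonomy is the full unitary group, or $\omega_i$ is locally symmetric. Since $\widetilde q(X_i)=0$, in both cases $X_i$ is hereditarily rationally connected by \cite[Prop.~6.2]{Dai26}.
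\end{proof}

\begin{rema}
The deck group acts by isometries, so it acts diagonally on $\C^q$ and on $\prod_iX_i$. Thus the Albanese morphism of the cover chosen in Step~1 is locally constant, with fiber $\prod_iX_i$ and isometric monodromy. This extends \cite[Thm.~D]{Dai26} to klt singularities.
\end{rema}

\section{Ample canonical bundle}

\begin{proof}[Proof of Theorem~\ref{E}]
Let $\theta\in c_1(K_X)$ be a K\"ahler form, and let $\omega=\theta+\ddc\varphi$ be the K\"ahler--Einstein metric of \cite{BG14}. We use two known estimates.
\begin{itemize}
\item By \cite[Prop.~5.9]{DGG23}, $\varphi$ has at worst $\log\log$ poles along $X_\sing$, that is, $\varphi\geq-C\log(2+\lambda)$. This gives condition $(b)$.
\item The second order estimate of \cite[\S4]{BG14} and \cite[\S3]{Son17}, with an exceptional divisor in Tsuji's trick, gives $\omega\leq Ce^{C\lambda}\kappa$.
\end{itemize}
The Monge--Amp\`ere equation and the first estimate give $\omega^n\geq C^{-1}e^{-C\lambda}\kappa^n$. Combining this with the second estimate and increasing $C$, we get
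\begin{equation}\label{two sided}
C^{-1}e^{-C\lambda}\kappa\leq\omega\leq Ce^{C\lambda}\kappa.
\end{equation}
In particular, $\omega$ is tame. So Theorem~\ref{B} applies, and there is no flat factor because $\Ric\omega=-\omega$.

The projection onto $\mathcal F_l$ is a holomorphic section of $\mathrm{End}(T_U)$ which is meromorphic on $\hX$. By \eqref{two sided}, its norm is bounded by a multiple of a power of $e^\lambda$. Since $\omega$ is Einstein, $\mathrm{End}(T_U)$ has zero mean curvature. By Lemma~\ref{Bochner}, the projection is parallel.

The holonomy representations $T_1,\dots,T_r$ are irreducible and pairwise non-isomorphic. So the lift of $\mathcal F_l$ is a sum of some of the $T_i$, and we take for $N_l$ the product of the corresponding $M_i$. If $X$ is klt, then $\varphi$ is bounded \cite{EGZ09}, and the last assertion follows from Theorem~\ref{C}.
\end{proof}

\end{document}
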